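\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\M}{\mathcal M}\newcommand{\T}{\mathcal T}\newcommand{\F}{\mathcal F}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\begin{document}
\title[Leaf closures of Veech's foliation]{Strata of $k$-differentials and the leaf closures of Veech's foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Flat surfaces with prescribed cone angles and holonomy form the leaves of a foliation of $\M_{g,n}$ introduced by Veech. The leaves with finite holonomy are the connected components of the strata of primitive $k$-differentials of finite area. We determine the closures of all the other leaves in genus at least two. Each of them is dense, except for one hyperelliptic leaf in three explicit families of angles. We also prove that the foliation is ergodic for all angles in positive genus. The key step is that every leaf of positive genus contains a degeneration in which two cone points merge or one cone point splits. It rests on the convexity of lengths along straight lines in period coordinates.
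\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $g\geq1$ and let $\theta=(\theta_1,\dots,\theta_n)$ be a nonempty tuple of positive real numbers different from $1$ with $\sum(\theta_i-1)=2g-2$. Every pointed Riemann surface in $\M_{g,n}$ carries a conformal flat metric with cone angles $2\pi\theta_i$, unique up to scale \cite{Tr}. Its holonomy is a character $\rho$ of the fundamental group of the punctured surface with values in $U(1)$. We denote by $\M^\circ\subset\M_{g,n}$ the locus where $\rho$ is nontrivial. Its complement is a projectivized stratum of abelian differentials when all $\theta_i$ are integers, and is empty otherwise. Veech \cite{Ve} showed that the deformations preserving $\rho$ define a real analytic foliation $\F_\theta$ of $\M^\circ$ with complex leaves of dimension $2g-3+n$. These leaves are the higher genus analogues of Thurston's spaces of flat spheres \cite{Th}.

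If the image of $\rho$ has finite order $k$, then the metric is given by a primitive $k$-differential of signature $\mu=(k(\theta_i-1))_i$, and the leaf is a connected component of $\mathbb P\Omega^k\M_g(\mu)^{\rm prim}$. Components of strata were classified for $k\le2$ by Kontsevich--Zorich, Lanneau, Boissy and Chen--Gendron \cite{KZ,La,Bo,CG}. For general $k$, the hyperelliptic components and the parity were studied in \cite{CG}, and the classification was completed by Apisa--Aygun \cite{AA}.

The strata account for only countably many leaves, and for none if some angle is irrational. The remaining leaves were studied in genus one by Ghazouani--Pirio \cite{GP1,GP2}. To our knowledge their closures have not been determined in higher genus. Our main result does this for all angles and all holonomies.

\begin{thm}\label{thm:main}
Suppose $g\geq2$. Every leaf of $\F_\theta$ is dense in $\M_{g,n}$, with exactly the following exceptions, which are closed algebraic subvarieties:
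\begin{itemize}
\item[(i)] All $\theta_i$ are rational and the leaf is a connected component of a stratum of primitive $k$-differentials.
\item[(ii)] Up to order $\theta$ is $(a,b)$, $(a,b,b)$ or $(a,a,b,b)$ with $a,b$ irrational, and the leaf is the locus of hyperelliptic curves on which each single point is a Weierstrass point and each pair of points of equal angle is conjugate.
\end{itemize}
\end{thm}

The leaves in (ii) interpolate the hyperelliptic components of \cite[Theorem~1.1]{CG}. The measurable counterpart of Theorem~\ref{thm:main} has no exception.

\begin{thm}\label{thm:erg}
For $g\geq1$ the foliation $\F_\theta$ is ergodic: a measurable union of leaves has zero or full Lebesgue measure.
\end{thm}

We deduce Theorem~\ref{thm:main} from a description of all closed invariant sets.

\begin{thm}\label{thm:iso}
For $g\geq1$, a closed subset of $\M^\circ$ which is a union of leaves is either $\M^\circ$ or transversally discrete.
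\end{thm}

Results of this type are known for the isoperiodic foliation of the Hodge bundle, by work of McMullen, Hamenst\"adt and Calsamiglia--Deroin--Francaviglia \cite{Mc,Ha,CDF}. Like the classification of components, our proof is an induction by degeneration. However, a general leaf of $\F_\theta$ is not algebraic and carries no action of $\mathrm{GL}_2^+(\RR)$, so the usual ways of reaching the boundary are not available. We show in Theorem~\ref{thm:elem} that every leaf nevertheless has one of the two elementary degenerations used for $k$-differentials in \cite{AA}. Near the boundary, Dehn twists act on the holonomy by translations. We show that these translations force any closed invariant set which is not transversally discrete to be open.

We do not decide whether two dense leaves with the same holonomy always coincide.

\subsection*{Applications}
Theorem~\ref{thm:main} shows that for $g\ge2$ the foliation $\F_\theta$ is minimal if and only if some angle is irrational and $\theta$ is not one of the tuples in (ii). In geometric terms, a flat surface of genus at least two with infinite holonomy, other than those in (ii), can be deformed with constant holonomy until it is arbitrarily close to any given flat surface with the same angles. Moreover, by Theorem~\ref{thm:iso}, a sequence of distinct components of strata with angles $\theta$ has dense union as soon as it accumulates at one point of $\M^\circ$.

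\subsection*{Organization}
In Section~\ref{sec:deg} we describe the leaves near nodal curves. In Section~\ref{sec:elem} we construct merges and splits. In Section~\ref{sec:twist} we study the action of Dehn twists. In Section~\ref{sec:proofs} we prove the three theorems.

\subsection*{Notations}
We fix a closed oriented surface $S$ of genus $g$ and a set $\Sigma=\{p_1,\dots,p_n\}$ of marked points. We write $\T$ for the Teichm\"uller space of $(S,\Sigma)$ and $H=H_1(S;\RR)$, with intersection form $\langle\,,\rangle$. A \emph{curve} on $S$ is a simple closed curve in $S\setminus\Sigma$, and we use the same letter for its class in $H$. Recall that this class is zero or primitive. We call $\theta_i$ the \emph{angle} at $p_i$ and put $\kappa_i=\theta_i-1$. A \emph{cylinder} is an embedded Euclidean cylinder without marked points. A saddle connection is \emph{simple} if its interior is embedded.

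\section{Marked leaves and their degenerations}\label{sec:deg}

In this section we lift the foliation to $\T$ and describe it near nodal curves. For the induction we allow the $\theta_i$ to be arbitrary real numbers with $\sum\kappa_i=2g-2$. We speak of \emph{finite area} when all of them are positive.

\subsection{Winding numbers}
Every $X\in\T$ carries a multivalued holomorphic one-form $\omega$ on $X\setminus\Sigma$ without zeros, with unitary monodromy $\rho$, and of order $\kappa_i$ at $p_i$. It is unique up to a scalar. The \emph{winding number} of a closed immersed loop $\gamma$ is
$$\chi(\gamma)=\frac1{2\pi \mathrm i}\int_\gamma d\log\omega(\dot\gamma)\in\RR,$$
so that $\rho=e^{2\pi \mathrm i\chi}$. The function $\chi$ is a real cohomology class on the unit tangent bundle of $S\setminus\Sigma$, equal to $1$ on the fiber and to $\theta_i$ on the small loop around $p_i$. Such classes form an affine space $A$ over $H$, where $(\chi+u)(\gamma)=\chi(\gamma)+\langle u,\gamma\rangle$. We obtain a map $h\colon\T\to A$, which is equivariant under the pure mapping class group. By twist-linearity \cite{HJ}, the Dehn twist about a curve $\delta$ and its inverse act by
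\begin{equation}\label{eq:twist}
\chi\longmapsto\chi\pm\chi(\delta)\,\delta .
\end{equation}

A point of $\T$ is \emph{regular} if $h$ is a submersion there. A \emph{marked leaf} with winding $\chi$ is a connected component of the set of regular points of $h^{-1}(\chi)$. We need the following three cases.

In genus zero, $A$ is a point and $\T$ is a single marked leaf.

In finite area, a point is regular if and only if $\rho$ is nontrivial (\cite{Ve}, see also \cite{ABW}). The leaves of $\F_\theta$ are the images of the marked leaves.

In genus one, $\T$ covers the space of tuples $(\tau;z_1,\dots,z_n)$ with $\im\tau>0$ and $z_i-z_j\notin\ZZ+\ZZ\tau$, taken modulo a common translation of the $z_i$. We have $\omega=e^{\lambda z}\prod\vartheta(z-z_i)^{\kappa_i}dz$ for the odd theta function $\vartheta$ and a suitable $\lambda$. By its quasi-periodicity, the real numbers $\alpha,\beta$ defined by
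\begin{equation}\label{eq:torus}
\sum\kappa_iz_i=\alpha\tau+\beta
\end{equation}
are affine coordinates of $h$. Hence all points are regular unless all $\kappa_i$ vanish.

\subsection{Smoothing}
Let $\sigma$ be a multicurve. Its \emph{pieces} are the components of $S\setminus\sigma$, with each boundary curve replaced by a marked point. A class $\chi\in A$ restricts to a winding $\chi_v$ on each piece $v$. A curve $e$ of $\sigma$ gives two marked points, of angles $\chi(e)$ and $-\chi(e)$. If $\chi(e)\neq0$, we say that the side with the positive angle lies \emph{above} $e$ and the other side \emph{below}.

\begin{df}
A multicurve $\sigma$ is \emph{admissible} for $\chi$ if $\chi(e)\neq0$ for all $e\in\sigma$ and the dual graph, directed downwards, has no directed cycle. It is \emph{spherical} if all its pieces have genus zero. We denote by $A_\sigma\subset A$ the open set of classes for which $\sigma$ is admissible.
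\end{df}

Closures of marked leaves are taken in the augmented Teichm\"uller space. The next statement is a version, for real angles, of the smoothing of multi-scale $k$-differentials \cite{BCGGM,CMZ} in the absence of residue conditions. As in \cite{CG}, its point is that a smoothing singles out one component.

\begin{prop}\label{prop:glue}
Let $\sigma$ be admissible for $\chi$, and for each piece $v$ let $L_v$ be a marked leaf with winding $\chi_v$. There is a unique marked leaf $L$ with winding $\chi$ whose closure meets $\prod L_v$, and this closure contains $\prod L_v$.

If $\sigma$ is spherical, denote this leaf by $L_\sigma(\chi)$. Then near every point of $A_\sigma$ there is a continuous section of $h$ whose value at each $\chi$ lies in $L_\sigma(\chi)$.
\end{prop}

\begin{proof}
Choose a symplectic basis $(a_j,b_j)$ of $H_1(S;\ZZ)$ made of symplectic bases of the pieces, of the curves of $\sigma$ outside a spanning tree (as $a$-cycles), and of lifts of the dual cycles of the graph (as $b$-cycles). Multiplying $\omega$ by the exponential of a primitive of a holomorphic one-form, we get a form $\omega_\chi$, unique up to a scalar, whose winding integrals along the $a_j$ are $\chi(a_j)$. Let $\Phi_j$ be its winding integral along $b_j$ minus $\chi(b_j)$. The map $\Phi\colon\T\to\CC^g$ is holomorphic and equals $(h-\chi)(b)-\Omega\cdot(h-\chi)(a)$, where $\Omega$ is the period matrix. Thus $h^{-1}(\chi)=\Phi^{-1}(0)$, and the regular points of this set are those where $\Phi$ is a submersion.

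Take plumbing coordinates $(y,t)$ at a point of $\prod L_v$, where $y$ parameterizes the pieces. The nearby points of $\T$ have coordinates $(y,\lambda)$ with $t_e=e^{\lambda_e}$ and $\re\lambda_e\ll0$. Write $\omega_\chi=\omega_0\exp\int\eta$, where $\omega_0$ is a meromorphic section of the relative dualizing sheaf which generates it at the nodes. Then $\eta$ is a stable differential of the third kind with prescribed residues and $a$-periods, so it is holomorphic in $(y,t)$ up to $t=0$. Its integral across the neck $e$ is $\pm\chi(e)\lambda_e$ plus a holomorphic function of $(y,t)$.

It follows that the $\Phi_j$ attached to the pieces are holomorphic in $(y,t)$ and restrict at $t=0$ to the equations of the $L_v$. By regularity they can be solved for some of the coordinates $y$, in terms of $t$ and of the other coordinates $y'$. The remaining equations, one for each basic cycle $b$ of the graph, read
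\begin{equation}\label{eq:cycle}
\sum_{e\in b}\pm|\chi(e)|\,\lambda_e=G_b(y',e^{\lambda}).
\end{equation}
Here $G_b$ is holomorphic near $t=0$, and the sign records whether $b$ crosses $e$ downwards or upwards.

Write \eqref{eq:cycle} as $D\lambda=G$. The real linear map $D$ has a right inverse $R$, since no $\chi(e)$ vanishes. Its kernel contains a positive vector: choose heights of the pieces which decrease along the directed edges, and divide the height differences by $|\chi(e)|$. Put $\lambda=\lambda'+Rx$ with $\lambda'\in\ker D$. When $\re\lambda'\ll0$, the equation $x=G(y',e^{\lambda'+Rx})$ has a unique solution near $G(y',0)$ by the contraction principle. Hence the zeros of $\Phi$ near our boundary point are regular, and they lie on a graph over the product of a ball in $y'$ with the nonempty convex set $\{\lambda'\in\ker D:\re\lambda'_e<-N\text{ for all }e\}$, for some large $N$. This graph is connected and accumulates at all nearby points of $\prod L_v$. The first claim follows because $\prod L_v$ is connected. The second holds because the construction depends continuously on $\chi$.
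\end{proof}

In this situation we say that $L$ \emph{degenerates along $\sigma$} to the leaves $L_v$. The proof also shows that the pieces of any nodal limit of $L$ have windings $\chi_v$. So such a limit gives a degeneration whenever the pinched multicurve is admissible and the pieces are regular.

\begin{cor}\label{cor:refine}
Suppose $L$ degenerates along $\sigma$ to the leaves $L_v$.
\begin{itemize}
\item[(i)] If each $L_v$ degenerates along a possibly empty $\sigma_v$, then $L$ degenerates along $\sigma\cup\bigcup\sigma_v$.
\item[(ii)] If $\sigma'\subset\sigma$ is admissible, then $L$ degenerates along $\sigma'$.
\end{itemize}
\end{cor}

\begin{proof}
Substituting acyclic graphs for the vertices of an acyclic graph gives an acyclic graph, and the closure of $L$ contains the closure of $\prod L_v$. This proves (i). For (ii), the curves of $\sigma\setminus\sigma'$ are admissible in each piece of $\sigma'$. Smooth them first, and then smooth $\sigma'$. The resulting leaf is $L$, by (i) and uniqueness.
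\end{proof}

In particular we can add to $\sigma$ any curve of nonzero winding number in a piece of genus zero, and we can delete the separating curves of $\sigma$.

\begin{lm}\label{lm:g1}
Let $L$ be a marked leaf of genus one. There are two independent classes in $H$, each of which is represented by both curves of a spherical multicurve $\{e,e'\}$ along which $L$ degenerates. With homologous orientations, $\chi(e)$ and $\chi(e')$ have opposite signs.

If $n=2$ and $L$ is given by $z_1-z_2=y\tau+x$ with $y\notin\ZZ$, then such a degeneration exists for the class of the period $1$, and $|\chi(e)|=|\chi(e')|$ only if $y\in\frac12+\ZZ$.
\end{lm}

\begin{proof}
The set of tuples satisfying \eqref{eq:torus} is connected, so $L$ covers it. Let $I=\{i:\kappa_i>0\}$ and $\kappa_I=\sum_{i\in I}\kappa_i$. For integers $m_i$ put $y=(\alpha-\sum m_i\kappa_i)/\kappa_I$, and suppose that $y\notin\ZZ$. Let $\tau\to\mathrm i\infty$ with $z_i=(m_i+y)\tau+c_i$ for $i\in I$ and $z_i=m_i\tau+c_i$ otherwise, where the $c_i$ are general constants with $\sum\kappa_ic_i=\beta$. This gives a path in $L$ converging to two spheres joined at two nodes. The winding numbers $w,w'$ of the two necks differ by $\kappa_I$. Their lengths are asymptotically proportional to the fractional part $\{y\}$ and to $1-\{y\}$, so \eqref{eq:cycle} gives $\{y\}w+(1-\{y\})w'=0$. Thus $w$ and $w'$ are nonzero with opposite signs, which is admissibility.

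If at least three $\kappa_i$ are nonzero, then $0<|\kappa_i|<\kappa_I$ for some $i$. We can then arrange $y\notin\ZZ$ for every basis of the lattice. If only $\kappa_1,\kappa_2$ are nonzero, then $z_1-z_2=y\tau+x$ with constant $(x,y)\notin\ZZ^2$. The construction then applies to at least two of the three classes $1$, $\tau$, $1+\tau$.
\end{proof}

\section{Merging and splitting cone points}\label{sec:elem}

In this section all surfaces have finite area and nontrivial holonomy. Angles equal to $1$ are allowed.

\begin{df}
Let $P\subset S$ be a disc with two marked points or an annulus with one marked point. Suppose $L$ degenerates along $\partial P$ and $P$ lies below each of its boundary curves. Following \cite{AA}, we call $P$ a \emph{merge} of $L$ in the first case and a \emph{split} in the second. The \emph{class} of a split is the class of its boundary curves in $H$, up to sign.
\end{df}

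The other pieces then have finite area. A merge undoes the operation of breaking up a zero in \cite{KZ,CG}. The goal of this section is the following result.

\begin{thm}\label{thm:elem}
Every marked leaf of finite area and positive genus has a merge or a split.
\end{thm}

\subsection{Periods and cylinders}
We use standard facts on flat surfaces (see \cite{MS,Ve}). Simple saddle connections with disjoint interiors extend to a geodesic triangulation with vertex set $\Sigma$. For given angles, the surfaces with bounded area and without short saddle connections form a compact set. The edge vectors of a triangulation form a twisted cocycle $z$ in the space
$$V=H^1_c(S\setminus\Sigma;\CC_\rho),\qquad\dim V=2g-2+n,$$
and nearby cocycles define surfaces in the same leaf. In positive genus $\dim V\geq2$, since a torus with one marked point has trivial holonomy. An arc $s$ between marked points defines a linear form $v\mapsto v(s)$ on $V$, up to a value of $\rho$. Two arcs are \emph{proportional} if their linear forms are.

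The next lemma is a form of the criterion for homologous saddle connections in \cite{MZ,AA}.

\begin{lm}\label{lm:rank}
Let $K$ be a subcomplex of a triangulation, with $E$ edges and $F$ triangles. The edges of $K$ span a subspace of $V^*$ of dimension $E-F-a$, where $a$ is the number of components of $S\setminus(K\cup\Sigma)$ with trivial holonomy.
\end{lm}

\begin{proof}
With coefficients in $\CC_\rho$ we have $H^2_c(S\setminus\Sigma)=0$. Hence $H^2_c(K\setminus\Sigma)=0$, and the sequence $V\to H^1_c(K\setminus\Sigma)\to H^2_c(S\setminus(K\cup\Sigma))\to0$ is exact. Its last two spaces have dimensions $E-F$ and $a$.
\end{proof}

\begin{lm}\label{lm:sw}
A compact flat surface $W$ with holonomy in $\{\pm1\}$, whose boundary is empty or made of horizontal saddle connections, contains a cylinder.
\end{lm}

\begin{proof}
Double $W$ along its boundary and pass to the holonomy cover, keeping all marked points. By \cite{SW} the closure of the horocycle orbit of this translation surface contains a horizontally periodic surface. The horocycle flow does not change the saddle connections coming from $\partial W$, so the horizontal closed geodesics of the limit avoid them. These geodesics persist on nearby points of the orbit, and shearing back gives a cylinder in $W$.
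\end{proof}

For flat spheres, quantitative results related to the following lemma are proved in \cite{FT}.

\begin{lm}\label{lm:finite}
A flat surface without cylinders has finitely many simple saddle connections.
\end{lm}

\begin{proof}
Otherwise it has infinitely many geodesic triangulations. We can choose a sequence of them in which some edges are fixed and the lengths of the others tend to infinity. Let $W$ be a component of the complement of the fixed edges which contains long edges. Every triangle of $W$ has a long side, hence at least two. As the area is bounded, two long sides $e,e'$ of a triangle are parallel up to an angle $O(1/(|e||e'|))$. A fixed polygonal loop in $W$ passes from $e$ to $e'$ only $O(|e|)$ times. Along this loop the direction of the long edges therefore turns by a total angle tending to zero. Thus $W$ has holonomy in $\{\pm1\}$, and we may assume that the directions of all its long edges tend to the horizontal.

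Suppose some boundary edge of $W$ is not horizontal. Since the area is finite, there is a band of horizontal segments with both ends on $\partial W$. Every point of $W$ is at distance $o(1)$ from a long edge. But an almost horizontal edge passing near the center of the band would cross $\partial W$. So the boundary is horizontal, and Lemma~\ref{lm:sw} gives a cylinder.
\end{proof}

\subsection{The case of a leaf with a cylinder}
We prove Theorem~\ref{thm:elem} when some surface of $L$ has a cylinder. The argument is close to the one for $k$-differentials in \cite{AA}. Cylinders persist under small deformations in the leaf. We may therefore assume that $z$ is generic, so that two arcs whose periods have real ratio are proportional.

Let $C$ be a maximal cylinder and let $K$ be the graph formed by its top boundary. Suppose $K$ has $E$ edges, and that $m$ of their $2E$ sides lie on the top of $C$, so $m\geq E$. Let $W_0$ be the component of $S\setminus K$ containing $C$.

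We claim that $W_0$ has nontrivial holonomy. Otherwise the vectors of its boundary sides sum to zero. The $m$ top sides point in the same direction, and their total length is at least that of all the other sides. Hence $m=E$, and all other sides belong to $W_0$ and point in the opposite direction. Then $\rho$ is trivial, a contradiction.

The edges of $K$ are proportional. By Lemma~\ref{lm:rank}, exactly $E-1$ components of $S\setminus K$ have trivial holonomy. Each of them has at least two sides, so $2(E-1)\leq2E-m$, that is, $m\leq2$. If $m=2$, then $W_0$ has no further side, so the core curve of $C$ separates $S$. There are thus three possibilities for each boundary of $C$:
\begin{itemize}
\item[(a)] It is a single side.
\item[(b)] It is folded onto one edge, which joins two cone points of cone angle $\pi$.
\item[(c)] It consists of two edges whose other sides bound a subsurface $W$ with trivial holonomy.
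\end{itemize}
Only (a) occurs if $C$ is non-separating.

In case (c) the two boundary edges of $W$ are parallel, so $W$ contains a cylinder by Lemma~\ref{lm:sw}. This cylinder is non-separating. Indeed, otherwise its core curve would bound a subsurface of $W$, contrary to Stokes' theorem. Replacing $C$ if necessary, we can exclude (c). Since $g\geq1$, the boundaries are not both folded. They are not glued to each other either, as $\rho$ is nontrivial.

Shear $C$ so that it is crossed by a perpendicular saddle connection $s$, and let its height tend to zero. This path stays in $L$ and only $s$ shrinks. The limit is the flat surface obtained by removing $C$ and identifying its two boundaries. Thus the boundary of a neighborhood $P$ of $s$ is pinched, and $P$ lies below it. The core curve of $C$ crosses $s$ once and has trivial holonomy. Hence $S\setminus s$ is connected and has the same holonomy group as $S$, so the upper piece is regular. Therefore $P$ is a merge or a split. \qed

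\subsection{The case of a leaf without cylinders}
We now assume that no surface of $L$ has a cylinder. We move along a straight line in $V$, chosen by an extremal property. The idea is reminiscent of the expansive motions of planar point sets \cite{RSS}.

Fix $X_0\in L$ with cocycle $z$, and let $\mathcal S$ be its set of simple saddle connections, which is finite by Lemma~\ref{lm:finite}. For $v\in V$ and $s\in\mathcal S$ put $r(s)=v(s)/z(s)$. For general $v$, the set $\Gamma\subset\mathcal S$ where $\re r$ is maximal consists of pairwise proportional arcs. In particular $\Gamma$ does not contain a triangulation. Adding a multiple of $z$ to $v$, we arrange that $r=1$ on $\Gamma$. Then there is $c>0$ such that
\begin{equation}\label{eq:gap}
|z(s)|\,(1-t\re r(s))\geq c\qquad\text{for }s\in\mathcal S\setminus\Gamma\text{ and }0\leq t\leq1 .
\end{equation}
Let $X_t$, for $0\le t<t_1$, be the path in $L$ with cocycle $z-tv$, where $t_1\leq1$ is maximal.

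\smallskip\noindent\emph{Step 1. Lengths are convex.}
The metric completion of the universal cover of $X_t\setminus\Sigma$ is CAT(0). So every homotopy class $s$ of arcs has a unique tight representative, which is a chain of saddle connections meeting at angles at least $\pi$. If $s$ is simple, so are the members of the chain. Let $\ell_s(t)$ be its length.

Fix a time $t$, and cut the chain into straight runs at the corners of angle greater than $\pi$. At nearby times the tight representative still passes through these corners. Its length is at most the sum of the lengths of the members of the chain. It is at least the sum, over the runs, of the projection of the period of the run on the direction it has at time $t$. The lower bound is an affine function of time, tangent to the upper bound at $t$. Hence $\ell_s$ is differentiable and convex.

Suppose $s$ is simple, with tight representative $s_1,\dots,s_m\in\mathcal S$ on $X_0$. Comparing the tangent lines of $\ell_s$ at $t$ and at $0$ gives
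\begin{equation}\label{eq:convex}
\ell_s(t)+(t'-t)\,\ell_s'(t)\ \geq\ \sum_{i=1}^m|z(s_i)|\,(1-t'\re r(s_i))\qquad\text{for }t\leq t'\leq1 .
\end{equation}
All terms on the right are nonnegative.

\smallskip\noindent\emph{Step 2. The arcs of $\Gamma$ remain saddle connections, and all other simple saddle connections of $X_t$ have length at least $c$.}
As long as the arcs of $\Gamma$ are saddle connections, they shrink by the factor $1-t$ without turning, so a tight chain of them remains tight. Consequently, for a simple saddle connection $s\notin\Gamma$ of $X_t$, some $s_i$ lies outside $\Gamma$. The right-hand side of \eqref{eq:convex} is then at least $c$ by \eqref{eq:gap}.

Suppose that at a first time $t$ some $s\in\Gamma$ breaks into several collinear saddle connections. For $t'=1$ the left-hand side of \eqref{eq:convex} vanishes for $s$, and it is additive over these parts. So the tight representative of each part on $X_0$ is a chain in $\Gamma$. The parts are saddle connections slightly before time $t$, hence they belong to $\Gamma$. But then they were already collinear before time $t$, which is absurd.

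\smallskip\noindent\emph{Step 3. We have $t_1=1$.}
The area of $X_t$ is a polynomial in $t$, so it is bounded. If $t_1<1$, then by Step~2 the $X_t$ stay in a compact set of flat surfaces. By \eqref{eq:convex}, simple arcs of bounded length on $X_t$ have bounded length on $X_0$. So the markings stay bounded as well, and the path extends beyond $t_1$.

\smallskip\noindent\emph{Step 4. The limit as $t\to1$.}
Cut $X_t$ along a maximal family of arcs of $\Gamma$ with disjoint interiors. Let $K$ be the union of these arcs and of the complementary components which are triangles, and let $W$ be any other component. Its boundary has length $O(1-t)$ and angles independent of $t$. By maximality and Step~2, its interior contains no simple saddle connection shorter than $c$.

All boundary angles of $W$ are at least $\pi$. Otherwise, tightening the boundary across a smaller angle would produce such a saddle connection of length $O(1-t)$, since $W$ is not a triangle. For the same reason, when $t$ is close to $1$, the points within distance $c/3$ of $\partial W$ form disjoint embedded collars without cone points, made of rectangles and circular sectors. No collar is a cylinder. So the modulus of each collar tends to infinity, and the collar converges to a punctured neighborhood of a cone point of positive angle.

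Along a subsequence $W$ therefore converges to a closed flat surface $\overline W$ of finite area. Its marking stays bounded. Indeed, by \eqref{eq:convex} a simple arc of bounded length on $X_t$ involves a bounded number of $s_i\notin\Gamma$, and the arcs of $\Gamma$ lie in $K$. Such an arc thus has bounded intersection number with any fixed curve in $W$. On the other side of the collars, the surface rescaled by $1/(1-t)$ is independent of $t$. Hence $X_t$ subconverges in the augmented Teichm\"uller space. The pinched multicurve is the boundary of a neighborhood $P$ of $K$, and $P$ lies below it.

If some $W$ had trivial holonomy, then $\overline W$ would contain a cylinder by Lemma~\ref{lm:sw}, and so would $X_t$ for some $t$. Thus all the $\overline W$ are regular. The edges of $K$ are proportional, so Lemma~\ref{lm:rank} gives $E-F=1$. This says that $P\setminus\Sigma$ has Euler characteristic $-1$. Each of its components has negative Euler characteristic, a puncture and a boundary curve. Hence $P$ is a disc with two marked points or an annulus with one. This completes the proof of Theorem~\ref{thm:elem}. \qed

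\subsection{Combining two degenerations}
We use Theorem~\ref{thm:elem} in the following form.

\begin{prop}\label{prop:alt}
Let $L$ be a marked leaf of finite area with $g\geq2$. Then at least one of the following holds:
\begin{itemize}
\item[(A)] $L$ degenerates along a nonempty set of separating curves, and each piece has finite area or genus at most one.
\item[(B)] $L$ has two splits whose classes $\gamma_1,\gamma_2$ are independent and satisfy $\langle\gamma_1,\gamma_2\rangle=0$.
\end{itemize}
\end{prop}

\begin{proof}
A merge or a split of class zero gives (A), so we assume that there is none. Then $L$ has a split of class $\gamma\neq0$. Choose a maximal family of disjoint splits $P_1,\dots,P_m$ of class $\pm\gamma$ such that $L$ degenerates along $\bigcup\partial P_i$. The dual graph is a cycle. Hence some upper piece $W$ has positive genus, and it has two new marked points. By Theorem~\ref{thm:elem} its leaf has a merge or a split $P'$. We use Corollary~\ref{cor:refine} freely.

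If $P'$ contains neither new point, then it is a merge or a split of $L$. By our assumption and by maximality, it is a split whose class is different from $0$ and $\pm\gamma$. This gives (B).

Otherwise let $Q\subset S$ be the union of $P'$ and of the $P_i$ attached to it. It lies below all its boundary curves, so $L$ degenerates along $\partial Q$. If $Q$ has positive genus, then $m=1$ and $P'$ merges the two new points. In this case $Q$ is a torus with one boundary curve, and (A) holds.

Suppose $Q$ has genus zero. It contains the marked point $p$ of some $P_i$, and $\theta_p>1$. If it contained a second point $q\in\Sigma$, a disc around $p$ and $q$ would be a merge, because $\theta_p+\theta_q-1>0$. So $P'$ is a split and $Q$ has three boundary curves $e_1,e_2,e_3$, of angles $-w_1,-w_2,-w_3<0$. An annulus in $Q$ which contains $p$ and is bounded by $e_1$ has angle $-(w_2+w_3+1)$ at its other boundary. It is therefore a split of class $e_1$, and likewise for $e_2$ and $e_3$. These three classes are nonzero by assumption. They are primitive and sum to zero, so they are pairwise independent. This gives (B).
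\end{proof}

\section{Dehn twists near the boundary}\label{sec:twist}

In this section we study the translations of $A$ produced by spherical degenerations, and we show that they reach all directions.

\subsection{Groups of translations}
Let $\mathcal C\subset\T$ be a union of marked leaves which is invariant under the mapping class group. Given a marked leaf $L$ with winding $\chi$, choose a local section of $h$ through a point of $L$. The \emph{trace} of $\mathcal C$ at $L$ is the germ at $\chi$ of the preimage of $\mathcal C$ under this section. It does not depend on the section, because $L$ is connected and $h$ is a submersion along it.

For a spherical multicurve $\sigma$ put
$$K_\sigma=\{\chi\in A_\sigma: L_\sigma(\chi)\subset\mathcal C\}.$$
By Proposition~\ref{prop:glue}, the germ of $K_\sigma$ at $\chi$ is the trace of $\mathcal C$ at $L_\sigma(\chi)$. In particular $K_\sigma$ is closed in $A_\sigma$ if $\mathcal C$ is closed in the regular locus.

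The curves which do not cross $\sigma$ all lie in the Lagrangian subspace of $H$ spanned by $\sigma$. Their winding numbers do not change when $\chi$ is translated along this subspace. The twist about such a curve $\delta$ preserves $\sigma$, so by uniqueness it permutes the leaves $L_\sigma(\chi)$. By \eqref{eq:twist} we conclude that
\begin{equation}\label{eq:inv}
\chi\in K_\sigma\ \Longrightarrow\ \chi+\Lambda_\sigma(\chi)\subset K_\sigma,
\end{equation}
where $\Lambda_\sigma(\chi)\subset H$ is the group generated by the vectors $\chi(\delta)\delta$ for all curves $\delta$ not crossing $\sigma$.

Let $\delta,\delta'$ be oriented curves not crossing $\sigma$, such that $\delta-\delta'$ is an integral combination of some curves $e_1,\dots,e_m$ of $\sigma$. Consider the classes $\chi\in A_\sigma$ with given values $w_l=\chi(e_l)$. For these classes $c=\chi(\delta')-\chi(\delta)$ is constant. Put $t=\chi(\delta)$, and let $G_t\subset\overline{\Lambda_\sigma(\chi)}$ be the closed subgroup generated by $t\delta$, $(t+c)\delta'$ and the $w_le_l$.

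\begin{lm}\label{lm:twist}
With this notation the following statements hold:
\begin{itemize}
\item[(i)] If $t_j\to t$ with $t_j\neq t$, then every limit $G$ of the groups $G_{t_j}$ contains $\RR(\delta-\delta')$. If $c\neq0$, it also contains $\RR\delta$.
\item[(ii)] If $c\neq0$, then $G_t$ contains $\RR\delta$ for all but countably many $t$.
\item[(iii)] If $G_t$ is discrete and $\delta$ is not in the span of the $e_l$, then $t$ and $t+c$ are linearly dependent over $\QQ$.
\end{itemize}
\end{lm}

\begin{proof}
Limits are taken in the compact space of closed subgroups of $H$. The annihilator of a closed subgroup is the group of linear forms which are integral on it. It determines the subgroup and depends continuously on it \cite{Co}. A form $y$ in the annihilator of $G_t$, where $t\ne0,-c$, satisfies
\begin{equation}\label{eq:char}
y(\delta)=\frac at,\qquad y(\delta')=\frac{a'}{t+c},\qquad \frac at-\frac{a'}{t+c}=b .
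\end{equation}
Here $a,a'\in\ZZ$, and $b=y(\delta-\delta')$ is determined by the numbers $y(e_l)\in w_l^{-1}\ZZ$. If the last equation holds for three values of $t$, then it holds identically. This forces $b=0$, and also $a=0$ when $c\neq0$. Since there are countably many triples $(a,a',b)$, we get (ii).

For (i), a form in the annihilator of $G$ is a limit of forms $y_j$ in the annihilators of the $G_{t_j}$. The triple $(a,a',b)$ of $y_j$ is eventually constant, while $t_j$ takes infinitely many values. Hence the limit vanishes on $\delta-\delta'$, and on $\delta$ if $c\neq0$.

For (iii), the $w_le_l$ generate a cocompact subgroup of their span. So the image of $G_t$ modulo this span is discrete, and it contains $t\delta$ and $(t+c)\delta$.
\end{proof}

\subsection{Irreducibility}
The following definition records the directions provided by Lemma~\ref{lm:twist} when $\chi$ moves in a direction $u$.

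\begin{df}
Let $L$ be a marked leaf with winding $\chi$ and let $u\in H$. A \emph{$u$-pair} consists of a spherical multicurve $\sigma$ along which $L$ degenerates and of two oriented curves $\delta,\delta'$ not crossing $\sigma$, such that $\langle u,\delta\rangle\neq0$ and $\delta-\delta'$ is an integral combination of curves of $\sigma$ orthogonal to $u$. The pair is \emph{strict} if $\chi(\delta)\neq\chi(\delta')$.

A subspace $U\subset H$ is \emph{stable} if for every $u\in U$ it contains $\delta-\delta'$ for each $u$-pair, and $\delta$ for each strict $u$-pair.
\end{df}

\begin{prop}\label{prop:irr}
Let $L$ be a marked leaf of finite area or of genus at most one.
\begin{itemize}
\item[(i)] For every nonzero $u\in H$ there is a strict $u$-pair.
\item[(ii)] The only stable subspaces are $0$ and $H$.
\end{itemize}
\end{prop}

\begin{proof}
We use induction on $\dim\T$. There is nothing to prove in genus zero. Note that (i) implies that $L$ has a spherical degeneration. It also implies that a stable subspace $U$ is symplectic, since for $0\neq u\in U$ it gives $\delta\in U$ with $\langle u,\delta\rangle\neq0$. In genus one (i) follows from Lemma~\ref{lm:g1}, and then (ii) follows. Now let $g\geq2$ and apply Proposition~\ref{prop:alt}.

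We first explain how pairs pass from a piece to $L$. By induction and Corollary~\ref{cor:refine}, a spherical degeneration of one piece extends to a spherical degeneration of $L$. In case (A) we have $H=\bigoplus H_v$. If $u$ has component $u_v$ in $H_v$, then a $u_v$-pair of $L_v$ is a $u$-pair of $L$. In case (B) let $L_i$ be the upper leaf of the split of class $\gamma_i$. Its homology is $\gamma_i^\perp/\RR\gamma_i$. If $u\in\gamma_i^\perp$ has image $\bar u$, then a $\bar u$-pair of $L_i$ is a $u$-pair of $L$, because $\gamma_i$ is the class of a pinched curve orthogonal to $u$. In both cases strictness is preserved.

In case (A), statement (i) now follows by induction. In case (B), if $\langle u,\gamma_i\rangle\neq0$ for some $i$, then the two boundary curves of that split form a strict $u$-pair. Indeed, with homologous orientations their winding numbers have opposite signs. Otherwise $u$ lies in both $\gamma_i^\perp$, its image in one of the quotients is nonzero, and we conclude by induction.

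For (ii), let $U\neq0$ be stable, hence symplectic. We claim that
\begin{equation}\label{eq:claim}
\text{no non-separating curve of a spherical degeneration $\sigma$ of $L$ lies in $U^\perp$.}
\end{equation}
Delete the separating curves of $\sigma$. The remaining curves span a Lagrangian subspace, so they do not all lie in $U^\perp$. If some of them do, then some piece has boundary curves $\delta\notin U^\perp$ and $e\in U^\perp$. Let $\delta'$ be a curve in this piece which bounds a pair of pants together with $\delta$ and $e$, oriented so that $\delta-\delta'=\pm e$. This is a $u$-pair for any $u\in U$ with $\langle u,\delta\rangle\neq0$. Hence $e\in U\cap U^\perp=0$, a contradiction. This proves \eqref{eq:claim}.

In case (A), let $v$ be a piece of positive genus. By \eqref{eq:claim} some $u\in U$ has $u_v\neq0$, and a strict $u_v$-pair shows that $U\cap H_v\neq0$. This subspace is stable for $L_v$, so it equals $H_v$ by induction. Thus $U=H$.

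In case (B), neither $\gamma_i$ lies in $U^\perp$ by \eqref{eq:claim}, so both lie in $U$. The subspace $(U\cap\gamma_1^\perp)/\RR\gamma_1$ is stable for $L_1$, and it contains the nonzero image of $\gamma_2$. By induction $U\supset\gamma_1^\perp$. As $U$ is symplectic, $U=H$.
\end{proof}

\section{Leaf closures and ergodicity}\label{sec:proofs}

We return to the setting of the introduction. Note that $\M^\circ$ is connected, being the complement of a proper subvariety. We apply Section~\ref{sec:twist} to the preimage $\mathcal C\subset\T$ of a union of leaves.

\subsection{Invariant sets}

\begin{proof}[Proof of Theorem~\ref{thm:erg}]
Let $\mathcal C$ be measurable, and let $f$ be the indicator function of its trace at a marked leaf with winding $\chi$. Let $U\subset H$ be the subspace of directions in which the distributional derivative of $f$ vanishes near $\chi$. Suppose $U\neq H$. Choose a nonzero $u\in U^\perp$ and a strict $u$-pair $(\sigma,\delta,\delta')$.

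By Lemma~\ref{lm:twist}~(ii) applied on the lines of direction $u$, the closure of $\Lambda_\sigma(\chi')$ contains $\RR\delta$ for almost every $\chi'$ near $\chi$. The group $\Lambda_\sigma(\chi')$ is constant on each coset of the span of $\sigma$. A measurable function invariant under a group of translations is almost everywhere invariant under each element of its closure. So \eqref{eq:inv} and Fubini's theorem give $\delta\in U$, which contradicts $\langle u,\delta\rangle\neq0$.

Hence $U=H$. The indicator function of our set is thus locally constant almost everywhere, and we conclude by connectedness of $\M^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Let $\mathcal C$ be closed in the regular locus. Suppose that its trace $K$ at some marked leaf with winding $\chi$ contains a sequence $\chi_j\to\chi$ with $\chi_j\neq\chi$. We show that $K$ is a neighborhood of $\chi$.

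Let $N\subset H_1(S;\QQ)$ be a maximal subspace on which infinitely many of the $\chi_j-\chi$ vanish, and keep only these indices. Then $N$ is proper, and for a curve $\delta\notin N$ we have $\chi_j(\delta)\neq\chi(\delta)$ for large $j$. Choose $u\in H$ with $u^\perp\cap H_1(S;\QQ)=N$, and take a strict $u$-pair. By Lemma~\ref{lm:twist}~(i) and \eqref{eq:inv}, the trace $K$ contains the germ of the line $\chi+\RR\delta$.

Let $U\neq0$ be a maximal subspace such that $K$ contains the germ of $\chi+U$. Take $u\in U$ and a $u$-pair. For each $\chi'\in\chi+U$ near $\chi$, apply Lemma~\ref{lm:twist}~(i) to the sequence $\chi'+u/j$. It shows that $K_\sigma$ contains $\chi'+\RR(\delta-\delta')$, and also $\chi'+\RR\delta$ if the pair is strict. By maximality $U$ is stable, so $U=H$ by Proposition~\ref{prop:irr}.

Thus the points of our closed set which are not transversally isolated form an open subset of $\M^\circ$. They also form a closed subset. So either there is no such point, or the set is all of $\M^\circ$.
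\end{proof}

Theorem~\ref{thm:iso}, applied to the closure of a leaf, and \eqref{eq:inv} give the following criterion.

\begin{cor}\label{cor:discrete}
If the image of a marked leaf $L$ with winding $\chi$ is not dense, then $\Lambda_\sigma(\chi)$ is discrete for every spherical degeneration $\sigma$ of $L$.
\end{cor}

\subsection{The case of rational angles}
We prove Theorem~\ref{thm:main} when all $\theta_i$ are rational. The leaves with finite holonomy are those in (i). Suppose that the holonomy of $L$ is infinite. Then $\chi$ induces a nonzero homomorphism $H_1(S;\ZZ)\to\RR/\QQ$. Choose $u\in H$ such that $u^\perp\cap H_1(S;\ZZ)$ is its kernel, and take a strict $u$-pair. The number $t=\chi(\delta)$ is irrational, while $c=\chi(\delta')-\chi(\delta)$ is rational and nonzero. By Lemma~\ref{lm:twist}~(iii) the group $\Lambda_\sigma(\chi)$ is not discrete. Hence the leaf is dense. \qed

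\subsection{The case of irrational angles}
Now suppose that $g\geq2$ and that some $\theta_i$ is irrational.

We first check that the loci in (ii) are leaves. The hyperelliptic involution preserves the flat metric. It acts on $A$ with linear part $-1$, so it has a unique fixed point there. Hence $h$ is constant on each component of the preimage of the locus. The locus is closed and connected, of dimension $2g-1+(n-2)=2g-3+n$. So it is a leaf.

Conversely, let $L$ be a marked leaf whose image is not dense. Let $\sigma$ be any spherical degeneration of $L$ without separating curves; one exists by Proposition~\ref{prop:irr}. For a boundary curve $e$ of a piece, let $\theta_e\neq0$ be its angle in that piece. Two boundary curves $e,f$ of a piece, with the boundary orientation, are \emph{opposite} if $e+f=0$ in $H$. Otherwise they are independent, since $e+f$ is the class of a curve. In particular each boundary curve has at most one opposite.

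A curve enclosing $e$ and a marked point $p_i$ has winding number $\pm(\theta_e+\kappa_i)$. A curve enclosing $e$ and $f$ has winding number $\pm(\theta_e+\theta_f-1)$. Corollary~\ref{cor:discrete} and Lemma~\ref{lm:twist}~(iii) give the following rules inside each piece:
\begin{itemize}
\item[(1)] $\kappa_i/\theta_e\in\QQ$ for every marked point $p_i$.
\item[(2)] If $e,f$ are opposite, then $\theta_e/\theta_f\in\QQ$.
\item[(3)] If $e,f$ are not opposite, then $\theta_e+\theta_f=1$ or both angles are rational.
\end{itemize}

\smallskip\noindent\emph{The pieces.}
Some $\kappa_i$ is irrational and the dual graph is connected, so these rules imply that all $\theta_e$ are irrational. Thus non-opposite curves satisfy $\theta_e+\theta_f=1$, and their angles are incommensurable. As no $\kappa_i$ vanishes, rule (1) shows that a piece containing a point of $\Sigma$ has exactly two boundary curves.

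Any other piece has at least three boundary curves. No three of them are pairwise non-opposite, since their angles would equal $1/2$. So there are at most four, and two of them are opposite. There cannot be exactly three, as the third would be separating. The piece therefore has two opposite pairs, with angles $(x,x)$ and $(1-x,1-x)$, and a curve between the two pairs separates $S$.

\smallskip\noindent\emph{The dual graph.}
It follows that the dual graph consists of $g$ cycles, joined in a tree-like way at vertices of valence four. Since $g\geq2$, every cycle contains such a vertex, and its two edges at this vertex have opposite directions along the cycle. If the cycle had a third edge, we could delete one of these two curves from $\sigma$ without creating a directed cycle. The new piece would have six boundary curves, or four boundary curves and a point of $\Sigma$. Both have just been excluded, for every choice of $\sigma$. So the graph is a chain of $g$ cycles of length two. The two curves of each cycle have the same winding number up to sign, and $\Sigma$ lies in the two end pieces.

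Consider an end piece, with boundary angles $(x,x)$. Its marked points satisfy $\sum\kappa_i=-2x$. Suppose there are at least two of them. If $x+\kappa_i\neq0$ for one of them, we could add to $\sigma$ a curve enclosing $p_i$ and one boundary curve, which would create a cycle of length three. Hence all these $\kappa_i$ equal $-x$, and there are exactly two. So $\theta$ is one of the tuples in (ii).

\smallskip\noindent\emph{The leaf.}
Add to $\sigma$ a separating curve in each middle piece, and a curve around each pair of marked points of equal angle. Their winding numbers are irrational, hence nonzero. Then delete the original curves. We find that $L$ degenerates to a chain of $g$ elliptic curves with two special points each, with a rational tail for each pair of marked points.

On each elliptic curve the leaf is given by $z_1-z_2=y\tau+x$. If $y\notin\ZZ$, Lemma~\ref{lm:g1} gives a further degeneration of $L$, whose two new curves have the same winding number up to sign by the above. So $2y\in\ZZ$, and changing the basis of the lattice gives $2x\in\ZZ$. Thus the two special points of each elliptic curve differ by a $2$-torsion point.

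Such a chain is an admissible double cover of a chain of rational curves, so it is a limit of the hyperelliptic locus in (ii). Let $L'$ be a marked leaf over this locus which accumulates at the same marked nodal curve. The windings of $L$ and $L'$ agree on all pieces. They are therefore equal, because all the pinched curves are separating. By the uniqueness in Proposition~\ref{prop:glue} we have $L=L'$. This completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
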